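# Long-range order for colorings of vertex-transitive graphs of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that uniformly random proper $q$-colorings have long-range order on every bipartite vertex-transitive graph of superlinear growth and degree at least $Cq^{20}$. Every division of the colors into two nearly equal parts, one for each bipartition class, gives its own Gibbs measure. More generally, for homomorphisms to an arbitrary finite graph, we show that a non-empty set of dominant patterns, closed under the symmetries of the model, gives rise to ordered Gibbs measures. This extends the long-range order established by Peled and Spinka on $\mathbb Z^d$ to all such graphs, and removes their assumption that the dominant patterns are equivalent.

## 1. Introduction

A uniformly chosen proper $q$-coloring is the zero-temperature limit of the $q$-state Potts antiferromagnet. All proper colorings have the same energy, so any order in the model must be caused by entropy. On a bipartite graph there is an obvious mechanism for this. One obtains many colorings by reserving half of the colors for one bipartition class and the remaining colors for the other.

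On $\mathbb Z^d$ in high dimensions, this mechanism does govern typical colorings. This was shown for $q=3$ in [17, 10], extended to positive temperature by Feldheim and Spinka [8], and proved for all $q$ by Peled and Spinka [18]. The latter authors also treated general discrete spin systems [19], provided that all competing ordered patterns are related by symmetries.

Two questions remain. The first is whether entropy-driven order needs a lattice. The known proofs use short cycles to make interfaces connected, and a unit translation to move a configuration from one bipartition class to the other. A general Cayley graph offers neither tool. The second question is whether order persists when the competing patterns are not related by symmetries.

We answer both questions for models with hard constraints. Large degree and superlinear growth suffice, and no symmetry between the patterns is needed.

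### 1.1. Main result

Throughout, $G=(V,E)$ is an infinite, connected, bipartite, vertex-transitive graph of finite degree $\Delta$, with bipartition classes $\mathrm{Even}$ and $\mathrm{Odd}$. Let $b(r)$ be the size of a ball of radius $r$. We assume that $G$ has *superlinear growth*, meaning that $b(r)/r$ is unbounded.

Let $H$ be a graph on $q\ge2$ vertices, called *colors*, with at least one edge and with loops allowed. An *$H$-coloring* is a graph homomorphism to $H$. A *Gibbs measure* is a probability measure on $H$-colorings of $G$ under which, given the colors outside any finite set, all $H$-colorings agreeing with them are equally likely.

A *pattern* is a pair $P=(P_{\rm e},P_{\rm o})$ of non-empty sets of colors such that every color of $P_{\rm e}$ is adjacent to every color of $P_{\rm o}$. It is *dominant* if $|P_{\rm e}||P_{\rm o}|$ takes its largest possible value, which we denote by $\omega$. We write $P(x)=P_{\rm e}$ for even $x$ and $P(x)=P_{\rm o}$ for odd $x$. Two patterns are *equivalent* if one is obtained from the other by an automorphism of $H$, possibly followed by exchanging the two sides.

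A vertex $x$ is a *$P$-defect* of a coloring $f$ if $f(x)\notin P(x)$. A set of vertices is *2-linked* if it is connected when vertices at distance at most two are declared adjacent. The 2-linked components of the set of $P$-defects are the *$P$-clusters* of $f$. Let $D_P(f,v)$ be the $P$-cluster containing $v$, taken to be empty if $v$ is not a defect.

**Theorem 1.1.** *There are absolute constants $C,c>0$ such that the following holds whenever $\Delta\ge Cq^{20}$. There is a non-empty set $\mathcal P$ of dominant patterns, closed under equivalence, and there are pairwise distinct Gibbs measures $(\mu_P)_{P\in\mathcal P}$, such that*
$$\int |D_P(f,v)|\,d\mu_P(f)\le e^{-c\Delta/q^5}\qquad\text{for all }P\in\mathcal P,\ v\in V .$$
*In particular, if all dominant patterns are equivalent, then each of them has such a measure.*

Thus, under $\mu_P$, a given vertex violates the pattern with probability at most $e^{-c\Delta/q^5}$, and violations do not percolate. Taking $H$ to be a complete graph gives the following.

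**Corollary 1.2.** *Let $q\ge3$ and $\Delta\ge Cq^{20}$. For every ordered partition of the colors into sets $P_{\rm e},P_{\rm o}$ whose sizes differ by at most one, there is a Gibbs measure for proper $q$-colorings of $G$ under which each vertex $x$ has its color in $P(x)$ with probability at least $1-e^{-c\Delta/q^5}$. These measures are distinct. Their number is $\binom q{q/2}$ for even $q$ and $2\binom q{\lfloor q/2\rfloor}$ for odd $q$.*

### 1.2. Remarks and open problems

**The hypotheses.** The degree must be large in terms of $q$, since proper colorings have a unique Gibbs measure when $q>2\Delta$, by Dobrushin's criterion. The growth assumption is also needed. A graph of linear growth has arbitrarily distant spheres of bounded size, and this forces uniqueness for uniformly random independent sets. We assume nothing about cycles, ends, amenability or unimodularity.

**Non-equivalent patterns.** Let $H$ be a star with center $0$, three leaves and a loop at every vertex. This is the Widom–Rowlinson model with three species. Its dominant patterns are the three patterns $(\{0,i\},\{0,i\})$ and the two in which one side is $\{0\}$. It falls outside [19] even on $\mathbb Z^d$, while Theorem 1.1 shows that it has multiple Gibbs measures. In general, $\mathcal P$ consists of the patterns maximizing a free energy given by a convergent series (Section 6).

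**What is not proved.** For colorings of $\mathbb Z^d$, the threshold in [18] is smaller than ours, and all periodic Gibbs measures of maximal entropy are classified there. We do not obtain such a classification. It would be interesting to find one for amenable $G$, to determine the best exponent in place of $20$, and to allow soft constraints.

### 1.3. Discussion

Galvin and Kahn [9] first proved entropy-driven order on $\mathbb Z^d$ in high dimensions, for independent sets, using the approximation method of Sapozhenko [20]. Their bound on the critical fugacity was recently improved to $C\log d/d$ by Hadas and Peled [11], whose passage to infinite volume uses reflection positivity. General $H$-colorings of tori of fixed even side length were analyzed by Engbers and Galvin [7] and by Jenssen and Keevash [13].

Beyond lattices, the closest work is that of Cannon, Helmuth and Perkins [3]. They prove phase coexistence for the hard-core model on one-ended bipartite transitive graphs with a bounded cycle basis, at a large fugacity depending on the basis and on the degree. They also call for results that need no such basis. Their order is driven by a large parameter, which uniformly random colorings do not have.

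For Bernoulli percolation, superlinear growth is known to imply a phase transition on transitive graphs [5]. Easo, Severo and Tassion [6] reproved this by counting minimal cutsets through a random construction. Karger's contraction algorithm [14] has since been used for the same purpose; see Hartarsky, Severo and Teixeira [12] and the work cited there. We use a variant of that algorithm. A bound on the number of cutsets is not enough here, because an interface with $n$ edges costs only a factor $e^{-cn/\Delta}$, with $c$ small.

### 1.4. Proof outline

We follow the scheme of Feldheim and Spinka [8]. They replace a single contour by a *breakup*, which records all phases meeting at an interface. They cover the breakups by a small family of *approximations*, and control the breakups within one approximation through vertex covers of its undetermined part. Three changes make this scheme work on a general graph.

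**The breakup.** We enlarge each color to a list, obtaining a maximal system of mutually compatible lists. Such a system is encoded by $q$ odd sets, one for each color. The breakup keeps those components of their boundaries that are attached to the interface under study.

**Approximations.** An interface may consist of edges that are far from one another, so it cannot be explored locally. We instead group the vertices into random cells of size about $\sqrt\Delta$, and recover a blurred copy of each odd set by randomly merging cells. The cost is $\exp(Cn\Delta^{-3/2}\log\Delta)$, which is negligible compared with the cost of the interface.

**Replacing the shift.** We do not move the configuration inside an interface. A counting identity extracts the entropy loss directly from the lists. The partition functions of the enclosed regions are then compared by Zahradník's form of Pirogov–Sinai theory [21]. This step also selects the set $\mathcal P$.

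### 1.5. Organization of the article

Section 2 collects preliminaries. Section 3 defines the breakup and deduces Theorem 1.1 from Lemmas 3.4, 3.5 and 3.7. Lemma 3.5 is proved in Section 4, Lemma 3.4 in Section 5, and Lemma 3.7 in Section 6.

## 2. Preliminaries

### 2.1. Notation

For $X\subset V$, let $N(X)$ be its set of neighbors and let $X^+=X\cup N(X)$. Let $B_r(X)$ be the set of vertices within distance $r$ of $X$. We write $\partial X$ for the edge boundary, $\partial_\bullet X$ for the set of vertices of $X$ with a neighbor outside $X$, and $X^\circ=X\setminus\partial_\bullet X$.

The *holes* of a finite set $X$ are the finite components of $V\setminus X$. The union of $X$ and its holes is denoted $\operatorname{hull}X$, and $X$ is *filled* if it has no holes. The following facts are immediate.

- The hull is finite, and $\partial\operatorname{hull}X\subset\partial X$.
- The hull of a connected set is connected.
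- A filled set containing $X$ contains $\operatorname{hull}X$.
- The hulls of two disjoint connected sets are nested or disjoint.

Some automorphism of $G$ exchanges the two classes, and the class-preserving automorphisms act transitively on each class. Every statement below therefore also holds with the classes exchanged.

**Constants.** The letters $C,c$ denote positive absolute constants, which may vary between occurrences. We always assume $\Delta\ge C_0q^{20}$, with $C_0$ a sufficiently large absolute constant.

### 2.2. Odd sets and contours

A set $X$ is *odd* if $\partial_\bullet X\subset\mathrm{Odd}$, and *even* if $\partial_\bullet X\subset\mathrm{Even}$. For a finite odd or even set, put $t(X)=|\partial X|/\Delta$. Counting edges shows that a finite odd set satisfies
$$t(X)=|X\cap\mathrm{Odd}|-|X\cap\mathrm{Even}| .$$

A *contour* is a finite, connected, filled set with at least two vertices that is odd or even. We set $\varepsilon(Y)=1$ for odd contours and $\varepsilon(Y)=-1$ for even contours.

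**Lemma 2.1.** *Let $O$ be an odd set such that neither $O$ nor its complement has an isolated vertex. Suppose that one of these two sets is finite, and call it $X$. Then there is a finite family of contours $Y\subset\operatorname{hull}X$ which cover $X$, whose boundaries partition $\partial O$, and for which*
$$\mathbf 1_O=\mathbf 1_{\{O\text{ is infinite}\}}+\sum_Y\varepsilon(Y)\mathbf 1_Y .$$

*Proof.* We show by induction on $|\partial X|$ that $\mathbf 1_X=\pm\sum_Y\varepsilon(Y)\mathbf 1_Y$, with the plus sign for odd $X$ and the minus sign for even $X$. The empty set needs no contours.

Each component of $\operatorname{hull}X$ is filled, since every other component is adjacent to an infinite component of $V\setminus\operatorname{hull}X$. These components are therefore contours of the same parity as $X$, and their boundaries partition $\partial\operatorname{hull}X$.

The set $X'=\operatorname{hull}X\setminus X$ has the opposite parity, and neither it nor its complement has isolated vertices. Moreover, $\partial X'=\partial X\setminus\partial\operatorname{hull}X$. Apply the induction hypothesis to $X'$ and use $\mathbf 1_X=\mathbf 1_{\operatorname{hull}X}-\mathbf 1_{X'}$. ∎

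### 2.3. Isoperimetry

The first lemma uses the packing argument of Benjamini, Finucane and Tessera [1].

**Lemma 2.2.** *We have $b(r)\ge\Delta r^{5/4}/16$ for every integer $r\ge1$.*

*Proof.* By transitivity and compactness, $G$ contains a bi-infinite geodesic $\gamma$. As the growth is superlinear, there are vertices arbitrarily far from $\gamma$. Choose $x$ at distance $2r+1$ from $\gamma$, and a nearest point $o\in\gamma$.

Consider the balls of radius $r$ around $x$, around $o$, and around the two points of $\gamma$ at distance $2r+1$ from $o$. They are disjoint and lie in $B_{3r+1}(o)$. Hence $b(3r+1)\ge4b(r)$, and so $b((3^k-1)/2)\ge4^{k-1}\Delta$ for $k\ge1$. The lemma follows because $3^{5/4}<4$. ∎

For a finite set $X$, define
$$\Phi_r(X)=\frac1{b(r)}\sum_{x\in X}|B_r(x)\setminus X| .$$
The next lemma is a version of the Coulhon–Saloff-Coste argument [4]. For odd sets, it holds with $|\partial X|/\Delta$ in place of $|\partial X|$.

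**Lemma 2.3.** *Every finite odd set $X$ satisfies $\Phi_r(X)\le6r\,t(X)$ for $r\ge1$.*

*Proof.* Assume $X\ne\emptyset$, and write $t=t(X)$ and $k=|X\cap\mathrm{Even}|$. If $r>k/t$, then $\Phi_r(X)\le|X|=2k+t\le3rt$. So assume $r\le k/t$.

Consider an orbit of directed edges under $\operatorname{Aut}(G)$, with out-degree $\alpha$ and in-degree $\beta$ at each vertex. Its edges entering $X\cap\mathrm{Even}$ start in $X\cap\mathrm{Odd}$, so $\beta k\le\alpha(k+t)$. In the same way, $\alpha k\le\beta(k+t)$. The number of its edges leaving $X$ is therefore
$$\alpha(k+t)-\beta k\le\alpha(k+t)-\frac{\alpha k^2}{k+t}\le2\alpha t .$$

Now consider an orbit of paths $(x_0,\dots,x_\ell)$ with $\ell\le r$. Let $n_i$ be the number of its paths with a prescribed $x_i$. Let $m_i$ be the number with a prescribed edge $(x_i,x_{i+1})$ from the corresponding edge orbit, and let $\alpha_i,\beta_i$ be the degrees of that edge orbit. Then $n_i=\alpha_im_i$ and $n_{i+1}=\beta_im_i$. Hence $n_i\le(1+t/k)^rn_0\le3n_0$, and at most
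$$\sum_{i<\ell}2\alpha_it\,m_i\le6rt\,n_0$$
paths of the orbit use an edge leaving $X$.

For each pair $x,y$ at distance at most $r$, divide a mass $1/b(r)$ equally among the geodesics from $x$ to $y$. The mass of a path is constant on each orbit, and the total mass starting at a vertex is one. Every geodesic from $X$ to its complement uses an edge leaving $X$. Summing over orbits gives the result. ∎

**Corollary 2.4.**

(a) *A finite odd set $X$ containing an even vertex satisfies $t(X)\ge c\Delta$ and $|X|\le Ct(X)^5$. In particular, these bounds hold for all contours.*

(b) *A finite set $S$ containing an even vertex satisfies $|S|\le C|\partial S|^5$.*

*Proof.* In (a) we have $|X|>\Delta$. Take $r=\lceil(32|X|/\Delta)^{4/5}\rceil$. Then $b(r)\ge2|X|$ by Lemma 2.2, so $|X|/2\le\Phi_r(X)\le6r\,t(X)$. This gives $t(X)\ge c\Delta(|X|/\Delta)^{1/5}$.

For (b), apply (a) to the odd set $S\cup N(S\cap\mathrm{Even})$, which has at most $\Delta|\partial S|$ boundary edges. ∎

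### 2.4. Lists

For a set $I$ of colors, let $I^\perp$ be the set of colors adjacent to every color in $I$. A dominant pattern satisfies $P_{\rm o}=P_{\rm e}^\perp$ and $P_{\rm e}=P_{\rm o}^\perp$. In particular, either side determines it.

A *list assignment* $L$ gives each vertex a non-empty set of colors. We write $L\subset L'$ for inclusion at every vertex, and we regard patterns as list assignments. An edge $xy$ is *compatible* if $L(x)\subset L(y)^\perp$. The assignment is *saturated* if
$$L(x)=\Big(\bigcup_{y\sim x}L(y)\Big)^\perp\qquad\text{for all }x .$$

For saturated $L$, call an edge $xy$ *bad* if $|L(x)||L(y)|<\omega$. Let $\Gamma(L)$ be the set of bad edges. The lists on any other edge form a dominant pattern.

If $L$ agrees with a dominant pattern $P$ outside a finite set, then regularity of $G$ gives
$$\rho(L):=\prod_x\frac{|L(x)|}{|P(x)|}=\prod_{xy\in E}\Big(\frac{|L(x)||L(y)|}{\omega}\Big)^{1/\Delta}.\tag{2.1}$$
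Since $\omega\le q^2$, a saturated $L$ of this kind satisfies
$$\rho(L)\le\exp\big(-|\Gamma(L)|/(q^2\Delta)\big).\tag{2.2}$$

For saturated $L$ and a color $i$, define the odd set $O_i=\{v\in\mathrm{Even}:i\in L(v)\}^+$. Put $\tau(x)=\{i:x\in O_i\}$. Then
$$L(x)=\tau(x)\ \text{ for even }x,\qquad L(x)=\tau(x)^\perp\ \text{ for odd }x.\tag{2.3}$$

The set $O_i$ has no isolated vertices. Neither does its complement: an even vertex whose neighbors all lie in $O_i$ has $i$ in its list, by saturation. Finally, $\partial O_i\subset\Gamma(L)$. Indeed, on a boundary edge, adding $i$ to the list of the even endpoint produces a larger pattern.

## 3. The breakup and the proof of the main theorem

### 3.1. Polymers

A *polymer* is a non-empty, finite, connected, filled set. Given a dominant pattern $Q$ and a polymer $S$, let $\mathcal C_Q(S)$ be the set of $H$-colorings of the induced graph $G[S]$ that have a $Q$-cluster $D$ with $\operatorname{hull}D^+=S$. In such a coloring, every vertex of $\partial_\bullet S$ is adjacent to $D$ and is not itself a defect.

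For finite $\Lambda\subset V$, define
$$z_Q(S)=\frac{|\mathcal C_Q(S)|}{\prod_{x\in S}|Q(x)|},\qquad \Xi_Q(\Lambda)=\sum_{\mathcal T}\prod_{S\in\mathcal T}z_Q(S),$$
where $\mathcal T$ ranges over families of pairwise disjoint polymers contained in $\Lambda$.

**Lemma 3.1.** *The number of $H$-colorings of $G[\Lambda]$ in which every $Q$-cluster $D$ satisfies $\operatorname{hull}D^+\subset\Lambda$ equals $\Xi_Q(\Lambda)\prod_{x\in\Lambda}|Q(x)|$. The term indexed by $\mathcal T$ counts those whose maximal hulls form $\mathcal T$.*

*Proof.* Distinct clusters have disjoint sets $D^+$, so their hulls are nested or disjoint. The restriction of the coloring to a maximal hull $S$ belongs to $\mathcal C_Q(S)$, and there are no defects outside the maximal hulls.

Conversely, choose an element of $\mathcal C_Q(S)$ for each $S\in\mathcal T$, and choose colors from $Q$ elsewhere. No inner boundary contains a defect. Hence the result is an $H$-coloring, and defects in different members of $\mathcal T$ are at distance at least three. Its maximal hulls thus form $\mathcal T$. ∎

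### 3.2. The breakup

Fix a dominant pattern $P$ and a vertex $o$. Let $S$ be a polymer with $o\in\partial_\bullet S$. Let $f\in\mathcal C_P(S)$, and let $D$ be its cluster with $\operatorname{hull}D^+=S$.

Put $F(x)=\{f(x)\}$ for $x\in S$ and $F(x)=P(x)$ otherwise. All edges are compatible for $F$. Define
$$L(v)=\Big(\bigcup_{u\sim v}F(u)\Big)^\perp\ \ (v\text{ even}),\qquad L(u)=\Big(\bigcup_{v\sim u}L(v)\Big)^\perp\ \ (u\text{ odd}).\tag{3.1}$$
Then $F\subset L$, and $L$ is saturated.

Every vertex outside $S$ has a neighbor outside $S$, so $L=P$ outside $S$. A vertex $x\in\partial_\bullet S$ has both a neighbor outside $S$ and a neighbor in $D$, so $L(x)\subsetneq P(x)$. Consequently $\partial S\subset\Gamma(L)$.

It follows that $O_i\subset S$ when $i\notin P_{\rm e}$, and that $V\setminus O_i\subset S$ when $i\in P_{\rm e}$. Apply Lemma 2.1 to each $O_i$, and call the resulting sets the *$i$-contours*. They are all contained in $S$.

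Every $z\in D$ lies in one of these contours. If $z$ is even, it lies in the finite set $O_{f(z)}$. If $z$ is odd, it lies outside $O_i$ for any $i\in P_{\rm e}$ not adjacent to $f(z)$.

We also need to mark regions occupied by non-dominant patterns. Call $x$ *deep* if all $\Delta^2$ edges meeting $x^+$ belong to $\Gamma(L)$. Using a fixed enumeration of $V$, choose a maximal disjoint family of sets $x^+$ with $x$ deep. Call these sets *stars*, and assign each the size $t=\Delta$.

The $i$-contours, labelled by their colors, and the stars are together called *pieces*. The *support* of a contour is the set of endpoints of its boundary edges. The support of a star is the star itself.

Start with $W=\{o\}$. As long as some undeclared piece meets $B_5(W)$, declare it *attached* and add its support to $W$. From now on, $W$ denotes the final set. Put
$$\sigma_i=\mathbf 1_{\{i\in P_{\rm e}\}}+\sum_{\text{attached $i$-contours }Y}\varepsilon(Y)\mathbf 1_Y.\tag{3.2}$$
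This function equals $\mathbf 1_{O_i}$ on $B_5(W)$, and is constant on each connected set avoiding $W$. It therefore takes values in $\{0,1\}$.

The *breakup* of $f$ around $o$ is the assignment $K$ obtained from (2.3) with $\tau(x)=\{i:\sigma_i(x)=1\}$. Write $V_K$ for the set of endpoints of its bad edges.

**Lemma 3.2.** *The breakup has the following properties.*

(a) *It is a saturated list assignment, and $K=L$ on $B_3(V_K)$.*

(b) *It equals $P$ outside $S$, and $\partial S\subset\Gamma(K)$. In particular, $K$ determines $S$.*

(c) *We have $|\Gamma(K)|\ge c\Delta^2$, and the sizes $t(Y)$ of the attached pieces sum to at most $2q|\Gamma(K)|/\Delta$.*

(d) *Every 2-linked component $Z$ of $\{x\in S:f(x)\notin K(x)\}$ satisfies $\operatorname{hull}Z^+\subset S\setminus V_K^+$.*

*Proof.* (a) By construction, $K=L$ on $B_5(W)$. Let $y$ be at distance at least three from $W$. Let $x$ be the vertex at distance exactly three from $W$ on a geodesic from $y$ to $W$. The function $\tau$ has one value $I$ on $y^+$, on the part of the geodesic from $y$ to $x$, and on $B_2(x)$. Also, $K=L$ on $B_2(x)$.

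If $(I,I^\perp)$ were not dominant, then $x$ would be deep, so $x^+$ would meet a star. That star would be attached, and hence contained in $W$. This is impossible.

Thus $K$ agrees with a dominant pattern on $y^+$, and is saturated at $y$. At vertices within distance two of $W$, saturation is inherited from $L$. We have also shown that $V_K\subset B_2(W)$, which completes (a).

(b) All contours lie in $S$, so $K=P$ outside $S$. We claim that every vertex of $D$ lies in an attached contour. This holds for a neighbor of $o$ in $D$. Suppose that $z\in D$ lies in an attached contour $Y$, and that $z'\in D$ is within distance two of $z$. Either $z'\in Y$, or $z'\in B_2(W)$, in which case every contour containing $z'$ is attached. The claim follows since $D$ is 2-linked.

Now let $x\in\partial_\bullet S$. It has a neighbor in an attached contour $Y$, and a neighbor outside $S\supset Y$. Hence $x$ belongs to the support of $Y$. Therefore
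$$\partial_\bullet S\subset W,\tag{3.3}$$
and the edges of $\partial S$ remain bad for $K$. Finally, $V\setminus S$ is the union of the infinite components of $(V,E\setminus\Gamma(K))$, so $K$ determines $S$.

(c) The boundary edges of attached contours are bad for $K$, as are the edges meeting attached stars. An edge lies in the boundary of at most one contour of each color, and meets at most two stars. This gives the upper bound, as $q+2\le2q$. The lower bound follows from Corollary 2.4(a), because some contour is attached.

(d) The connected set $Z^+$ is at distance at least five from $W$. By (3.3), it lies in $S$, and so does its hull. It suffices to show that no hole of $Z^+$ meets $W$, since the hull then avoids $B_4(W)\supset V_K^+$.

The vertex $o$ is not in a hole, as it is adjacent to an infinite component of $V\setminus S$. Suppose that some attached piece has a support vertex in a hole, and let $Y$ be the first such piece in the order of attachment.

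We claim that $Y$ lies in that hole. This is clear for a star. If $Y$ is a contour, then $Z^+$ is either contained in $Y$ or disjoint from it. In the first case, $\operatorname{hull}Z^+\subset Y$. But the hole contains both endpoints of an edge of $\partial Y$, which is a contradiction. In the second case, the union of $Y$ and its support is connected and avoids $Z^+$, so it lies in the hole.

Some vertex of $Y$ is within distance five of $o$ or of the support of an earlier piece. A shortest path from this vertex to that set avoids $Z^+$, and so stays in the hole. This contradicts the choice of $Y$. ∎

### 3.3. The Peierls estimate

With $P$ and $o$ still fixed, let $\mathcal K_n$ be the set of all breakups $K$ with $|\Gamma(K)|=n$, as $S$ and $f$ vary. For such a $K$, put $M_K=S\cap V_K^+$. Let $p(K)$ be the fraction of elements of $\prod_{x\in M_K}K(x)$ that are restrictions of colorings with breakup $K$.

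**Definition 3.3.** An *approximation* is a list assignment $A$ in which every vertex meets at most $\sqrt\Delta$ incompatible edges. It *approximates* $K$ if $K\subset A$.

The first key lemma says that few approximations are needed.

**Lemma 3.4.** *For every $n$, there is a family of at most $\exp(Cq^3n\Delta^{-3/2}\log\Delta)$ approximations such that every $K\in\mathcal K_n$ is approximated by one of them.*

The second bounds the total weight within one approximation.

**Lemma 3.5.** *For every $n$ and every approximation $A$,*
$$\sum_{K\in\mathcal K_n,\ K\subset A}\rho(K)p(K)\le\exp\Big(-\frac n{8q^5\Delta}\Big).$$

Set $\eta=\Delta^{-6}$. To account for the regions enclosed by a breakup, define
$$\Xi^*(S)=\max\prod_Q\Xi_Q(\Lambda_Q)\,e^{-4\eta|\partial\Lambda_Q|},\qquad \widehat w_P(S)=\frac{z_P(S)}{\Xi^*(S)}.$$
The maximum is over partitions $(\Lambda_Q)$ of $S^\circ$ indexed by the dominant patterns, with empty parts allowed.

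**Proposition 3.6.** *For every dominant pattern $P$ and every vertex $v$,*
$$\sum_{S\ni v}|S|\,e^{|\partial S|/\Delta^2}\,\widehat w_P(S)\le e^{-c\Delta/q^5}.$$

*Proof.* Fix $o$ and $K\in\mathcal K_n$, and let $S$ be the polymer determined by $K$. Let $\Lambda_Q$ be the set of vertices of $S\setminus V_K^+$ at which $K$ agrees with $Q$. These sets partition $S\setminus M_K$, and no edge joins two of them.

By Lemmas 3.1 and 3.2(d), the number of colorings with breakup $K$ is at most
$$p(K)\prod_{x\in S}|K(x)|\ \prod_Q\Xi_Q(\Lambda_Q).$$

Add $M_K\cap S^\circ$ to $\Lambda_P$. This can only increase $\Xi_P(\Lambda_P)$, and it produces a partition of $S^\circ$. Every boundary edge of a part meets $V_K^+$, so the boundaries have total size at most $2\Delta|V_K^+|\le8\Delta^2n$. Therefore
$$\prod_Q\Xi_Q(\Lambda_Q)\le\Xi^*(S)\,e^{32n/\Delta^4}.$$
Writing $S(K)$ for the polymer of $K$, we obtain, whenever $o\in\partial_\bullet S$,
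$$\widehat w_P(S)\le\sum_n\ \sum_{K\in\mathcal K_n,\ S(K)=S}\rho(K)p(K)\,e^{32n/\Delta^4}.$$

Since $\Delta\ge C_0q^{20}$, Lemmas 3.4 and 3.5 give
$$e^{n/\Delta^2+32n/\Delta^4}\sum_{K\in\mathcal K_n}\rho(K)p(K)\le\exp\Big(-\frac n{12q^5\Delta}\Big).$$
For $K\in\mathcal K_n$, Lemma 3.2 and Corollary 2.4(b) show that $n\ge c\Delta^2$, $|\partial S|\le n$ and $|S|\le Cn^5$.

Fix a geodesic ray from $v$. If $v\in S$, then one of the first $|S|$ vertices of this ray belongs to $\partial_\bullet S$, and we take it as $o$. The sum in the proposition is thus at most
$$\sum_{n\ge c\Delta^2}(Cn^5)^2\exp\Big(-\frac n{12q^5\Delta}\Big)\le e^{-c\Delta/q^5}.\qquad∎$$

### 3.4. Proof of Theorem 1.1

Define
$$w_Q(S)=\frac{z_Q(S)}{\Xi_Q(S^\circ)},\qquad u_Q(S)=\widehat w_Q(S)\,e^{|\partial S|/\Delta^3}.$$
The remaining ingredient allows us to replace $\Xi^*(S)$ by the partition function of the surrounding pattern.

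**Lemma 3.7.** *There is a non-empty set $\mathcal P$ of dominant patterns, closed under equivalence, such that $w_P(S)\le3u_P(S)$ for all $P\in\mathcal P$ and all polymers $S$.*

*Proof of Theorem 1.1.* Let $P\in\mathcal P$, and let $\Lambda$ be the hull of a ball. Choose uniformly an $H$-coloring of $G[\Lambda]$ with no $P$-defects on $\partial_\bullet\Lambda$. Since $\Lambda$ is filled, these are exactly the colorings counted in Lemma 3.1.

We have $\Xi_P(\Lambda)\ge\Xi_P(S^\circ)\,\Xi_P(\Lambda\setminus S)$ for every polymer $S\subset\Lambda$. The probability that $S$ is a maximal hull is therefore
$$\frac{z_P(S)\,\Xi_P(\Lambda\setminus S)}{\Xi_P(\Lambda)}\le w_P(S).$$
By Lemma 3.7 and Proposition 3.6,
$$\mathbb E|D_P(f,v)|\le\sum_{S\ni v}|S|\,w_P(S)\le e^{-c\Delta/q^5}.$$

Extend the coloring by colors from $P$, let the radius of the ball tend to infinity, and take a subsequential limit $\mu_P$. This is a Gibbs measure. The bound passes to the limit, since each event $\{|D_P(f,v)|\ge k\}$ is local.

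Let $Q\in\mathcal P$ differ from $P$. As both are dominant, there are a vertex $x$ and a color $i\in P(x)\setminus Q(x)$. Under $\mu_P$, with probability at least $1/2$ no neighbor of $x$ is a defect. Given such colors on the neighbors, $f(x)=i$ with probability at least $1/q$. Thus $\mu_P(f(x)=i)\ge1/(2q)$, whereas $\mu_Q(f(x)=i)\le e^{-c\Delta/q^5}<1/(2q)$. The measures are distinct. ∎

## 4. The weight of an approximation

In this section, we prove Lemma 3.5. Put $t=n/\Delta$, and assume that $A$ approximates at least one $K\in\mathcal K_n$. Let $J$ be the graph of edges that are incompatible for $A$. Let $U$ be the set of their endpoints, and let $m$ be the largest size of a matching in $J$.

Let $K\in\mathcal K_n$ with $K\subset A$. Saturation implies that $K=A$ outside $U$.

If $K(x)\ne A(x)$, then every edge at $x$ that is compatible for $A$ is bad for $K$, since the list of $x$ can be enlarged on that edge. Such a vertex meets at least $\Delta/2$ bad edges, so there are at most $4t$ of them. Every edge of $J$ contains one. Consequently,
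$$|E(J)|\le4t\sqrt\Delta,\qquad U\subset V_K^+ .$$
By (2.1),
$$\rho(A)\le q^{2|E(J)|/\Delta}\le q^{8t/\sqrt\Delta}.\tag{4.1}$$

We give one bound for small $m$ and another for large $m$.

### 4.1. Small vertex covers

The endpoints of a maximum matching form a vertex cover $Z$ of $J$, of size $2m$. For $x\notin Z$, saturation gives
$$K(x)=A(x)\cap\Big(\bigcup_{y\in N(x)\cap Z}K(y)\Big)^\perp .$$
Indeed, the edges from $x$ to vertices outside $Z$ are compatible for $A$.

Thus $K$ is determined by its restriction to $Z$, and $A$ approximates at most $4^{qm}$ breakups. By (2.2), the sum in Lemma 3.5 is at most $4^{qm}e^{-t/q^2}$. This proves the lemma when $m\le t/(4q^3)$.

### 4.2. Large matchings

Extend each coloring with breakup $K$ by arbitrary colors from $P$ outside its polymer. Let $\mathcal E(K)$ be the set of restrictions to $U$ of all these extensions. Since $U\subset V_K^+$, Lemma 3.2(a) gives $\mathcal E(K)\subset\prod_{x\in U}K(x)$. The definition of $p(K)$ gives $p(K)\le|\mathcal E(K)|/\prod_{x\in U}|K(x)|$. As $K=A$ outside $U$,
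$$\rho(K)p(K)\le\rho(A)\,\frac{|\mathcal E(K)|}{\prod_{x\in U}|A(x)|}.\tag{4.2}$$

**Lemma 4.1.** *The sets $\mathcal E(K)$, for $K\in\mathcal K_n$ with $K\subset A$, are pairwise disjoint.*

*Proof.* Suppose that two extended colorings $f_1,f_2$ agree on $U$. Denote their breakups by $K_1,K_2$ and their polymers by $S_1,S_2$.

We first show that $S_1=S_2$. Suppose that $S_1\not\subset S_2$. All components of $V\setminus S_2$ are infinite, so there is a vertex $x\in\partial_\bullet S_1\setminus S_2$. It has a neighbor $z$ with $f_1(z)\notin P(z)$, and $f_1(z)\in K_1(z)$ by Lemma 3.2(a,b).

On the other hand, $K_2(x)=P(x)$, so $K_2(z)\subset P(z)$. Hence $K_1(z)\ne K_2(z)$, and so $z\in U$. But then $f_1(z)=f_2(z)\in K_2(z)\subset P(z)$, a contradiction. By symmetry, $S_1=S_2$.

The assignments $F_1,F_2$ of Section 3.2 now agree on $U$. Let $v\in U$ be even and let $j\in\{1,2\}$. By (3.1) and Lemma 3.2(a), we have $K_j(v)=(\bigcup_{u\sim v}F_j(u))^\perp$. For a neighbor $u\notin U$, we have $F_j(u)\subset K_j(u)=A(u)$, and $K_j(v)\subset A(u)^\perp$. Therefore
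$$K_j(v)=\Big(\bigcup_{u\in N(v)\cap U}F_j(u)\ \cup\bigcup_{u\in N(v)\setminus U}A(u)\Big)^\perp .$$
The right side does not depend on $j$. Thus $K_1$ and $K_2$ agree at every even vertex, and by saturation they agree everywhere. ∎

Every element of $\mathcal E(K)$ maps the edges of $J$ to edges of $H$. A uniform element of $\prod_{x\in U}A(x)$ fails to do so on a given edge of $J$ with probability at least $q^{-2}$. These failures are independent along a matching.

By (4.1), (4.2) and Lemma 4.1, the sum in Lemma 3.5 is at most
$$q^{8t/\sqrt\Delta}\,e^{-m/q^2}.$$
For $m>t/(4q^3)$, this is at most $e^{-t/(8q^5)}$. The proof of Lemma 3.5 is complete. ∎

## 5. Approximations

This section proves Lemma 3.4 in three steps. We first blur a single contour, then combine the blurred contours of a breakup, and finally remove incompatible edges.

### 5.1. Rough copies of a contour

A finite set $R$ is a *rough copy* of an odd contour $Y$ if
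$$Y\cap\mathrm{Even}\subset R,\qquad R\cap\mathrm{Odd}\subset Y,\qquad|R\triangle Y|\le8t(Y).$$
For an even contour, exchange the classes in this definition.

**Lemma 5.1.** *For every vertex $v$ and integer $t$, there is a family of at most $\exp(Ct\Delta^{-1/2}\log\Delta)$ sets which includes a rough copy of every contour $Y\ni v$ with $t(Y)=t$.*

*Proof.* We may assume $t\ge c\Delta$, by Corollary 2.4. A factor $2(\Delta+1)$ in the size of the family is then negligible. By symmetry, and by replacing $v$ with a neighbor if necessary, it suffices to treat odd contours and even $v$.

We construct a random set, independently of $Y$, which is a rough copy of any given such $Y$ with probability at least
$$\exp(-Ct\Delta^{-1/2}\log\Delta).\tag{5.1}$$
This suffices. The number of connected sets of size $k+1$ containing $v$ is at most $(e\Delta)^k$ (see [2]). By Corollary 2.4, there are thus at most $\exp(Ct^5\log\Delta)$ contours to cover. Take $Ct^5\log\Delta$ times the reciprocal of (5.1) independent samples. With positive probability, they include a rough copy of every one of these contours.

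**Cells.** Mark each vertex independently with probability $\Delta^{-1/2}$. Each vertex $x$ then chooses, independently, a uniform marked neighbor $\pi(x)$. If it has no marked neighbor, it chooses a uniform neighbor. By exchangeability, $\pi(x)$ is uniform on $N(x)$.

The non-empty fibers of $\pi$ are called *cells*. A cell is *small* if it has fewer than $\sqrt\Delta/4$ vertices.

A given vertex lies in a small cell with probability at most $e^{-c\sqrt\Delta}$. To see this, condition on a vertex $y$ being marked. By Chernoff's bound, outside an event of probability $e^{-c\sqrt\Delta}$, every neighbor of $y$ has at most $2\sqrt\Delta$ marked neighbors. The size of $\pi^{-1}(y)$ then dominates a binomial variable with parameters $\Delta$ and $1/(2\sqrt\Delta)$. Apply Chernoff's bound again, and sum over the neighbors $y$ of the given vertex. The probability that it has no marked neighbor is at most $e^{-\sqrt\Delta}$.

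Fix $Y$, and put $R=\pi^{-1}(Y)$. Since $Y$ is odd, we have $Y\cap\mathrm{Even}\subset R$ and $R\cap\mathrm{Odd}\subset Y$. Also,
$$\mathbb E|R\triangle Y|=2|\partial Y|/\Delta=2t .$$
There are at most $4\Delta^4t$ vertices within distance three of the support of $Y$. By Markov's inequality, with probability at least $1/2$ both of the following hold:

(i) $|R\triangle Y|\le8t$, so that $R$ is a rough copy of $Y$;

(ii) at most $t/\Delta$ vertices within distance three of the support of $Y$ lie in small cells.

Condition on such a choice of $\pi$. By (i) and Lemma 2.3,
$$\Phi_r(R)\le\Phi_r(Y)+|R\triangle Y|\le10rt\qquad(r\ge2).\tag{5.2}$$

The set $R$ is 2-linked, because it contains the 2-linked set $Y\cap\mathrm{Even}$ and lies within distance two of it. Similarly, $V\setminus R$ contains $\mathrm{Odd}\setminus Y$ and lies within distance two of it. Hence all 2-linked components of $V\setminus R$ are infinite.

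**Contraction.** Begin with the cells as *blocks*. Perform rounds indexed by $s=1,2,4,\dots$. In round $s$, let $r=r(s)$ be the least integer $r\ge2$ with $b(r)\ge4s$.

Every block $X$ with fewer than $2s$ vertices independently chooses a uniform pair $(x,y)$ with $x\in X$ and $y\in B_r(x)\setminus X$. We then merge the blocks joined by chosen pairs. By induction, all blocks have at least $s$ vertices at the start of round $s$.

The output is the block containing $v$ at the start of round $2^j$, where $j\ge0$ is chosen independently with probability $2^{-j-1}$.

Call a pair *crossing* if exactly one of its vertices belongs to $R$. Suppose that no crossing pair has been chosen before round $s$, and that $R$ is not yet a single block. Every block is then contained in $R$ or in its complement. By the connectivity properties above, each block that makes a choice has a non-crossing pair available.

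If such a block has $N$ available pairs, of which $N'$ are crossing, then
$$sb(r)/2\le N\le2sb(r),\qquad N'\le N-1 .$$
The choice of $r$ gives $\log N\le C\log(s\Delta)$. By convexity,
$$-\log(1-N'/N)\le2(N'/N)\log N .$$
The numbers $N'$ sum to at most $2b(r)\Phi_r(R)$ over all blocks. By (5.2), the conditional probability that round $s$ chooses no crossing pair is at least $e^{-c_s}$, where
$$c_s=Ct\,\frac{r(s)\log(s\Delta)}{s}.$$
Lemma 2.2 gives $r(s)\le2+(64s/\Delta)^{4/5}$. Summing over powers of two,
$$\sum_{s>\sqrt\Delta/8}c_s\le Ct\Delta^{-1/2}\log\Delta .$$

For $s\le\sqrt\Delta/8$, we use a different bound. Here $r=2$, and only unions of small cells make a choice. If $(x,y)$ is a crossing pair, then $x$ is within distance three of the support of $Y$, since exactly one of $\pi(x),\pi(y)$ belongs to $Y$. By (ii), at most $t/\Delta$ of the choosing blocks have a crossing pair. Each avoids such pairs with probability at least $1/N\ge\Delta^{-3}$. These early rounds therefore contribute a factor of at least $\exp(-Ct\Delta^{-1}\log^2\Delta)$.

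If crossing pairs are always avoided, then $R$ is a single block at the start of some round $2^j\le|R|$. This value of $j$ is selected with probability at least $1/(2|R|)\ge ct^{-5}$. Multiplying the bounds and using $t\ge c\Delta$ yields (5.1). ∎

### 5.2. Rough copies of a breakup

Assume $\mathcal K_n\ne\emptyset$, and put $T=\lfloor2qn/\Delta\rfloor$. By Lemma 3.2(c), $T\ge c\Delta$.

**Lemma 5.2.** *There is a family of at most $\exp(CT\Delta^{-1/2}\log\Delta)$ list assignments such that every $K\in\mathcal K_n$ is contained in a member that differs from $K$ at no more than $8T$ vertices.*

*Proof.* Fix a coloring with breakup $K$. The sizes of its attached pieces sum to at most $T$, and each size is at least $c\Delta$. Their number $m$ is thus at most $CT/\Delta$.

Let $R$ be a rough copy of an odd contour $Y$. Every edge of $\partial Y$ is the middle edge of a path of length three from $Y\cap\mathrm{Even}$ to $\mathrm{Odd}\setminus Y$. This path crosses $\partial R$. Hence the support of $Y$ lies within distance one of the endpoints of $\partial R$. Moreover, $|\partial R|\le9\Delta t(Y)$. The same holds for even contours.

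Define the *zone* of $Y$ to be the set of vertices within distance six of an endpoint of $\partial R$. The zone of a star $Y$ is $B_5(Y)$. In either case, the zone contains all vertices within distance five of the support, and has at most $\Delta^8t(Y)$ vertices.

We describe the attached pieces using a queue, initially listing $B_5(o)$. Read its entries in order. At an entry $v$, describe each attached piece containing $v$ that has not yet been described, and append its zone to the queue. A star is described by its center. A contour $Y$ is described by its color, its parity, its size $t(Y)$, and a rough copy from the family that Lemma 5.1 provides for $v$ and $t(Y)$. Zones are listed according to a fixed enumeration of $V$.

Every attached piece is eventually described, and the total length of the queue is at most $2\Delta^8T$. A description is determined by the queue positions at which pieces are found, their sizes, their kinds, and the indices of the rough copies. Here a kind is a choice of color and parity, or of the center of a star. The number of descriptions is at most
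$$\sum_{m\le CT/\Delta}\binom{2\Delta^8T+m}{m}\binom Tm(3\Delta)^m\,e^{CT\Delta^{-1/2}\log\Delta}\le e^{C'T\Delta^{-1/2}\log\Delta}.$$

Given a description, define $\sigma_i'$ by replacing each contour in (3.2) with its rough copy. The inclusions defining a rough copy show that $\sigma_i'\ge\sigma_i$ on even vertices and $\sigma_i'\le\sigma_i$ on odd vertices. Apply (2.3) with $\tau(x)=\{i:\sigma'_i(x)\ge1\}$. The resulting assignment contains $K$. It differs from $K$ only on the union of the sets $R\triangle Y$, which has at most $8T$ vertices. ∎

### 5.3. Proof of Lemma 3.4

The last step is the container algorithm of Kleitman and Winston [15], in the spirit of [20].

Let $A'$ be an assignment supplied by Lemma 5.2 for $K$. Regard an assignment as a set of pairs $(x,i)$, consisting of a vertex and a color in its list. Say that $(x,i)$ and $(y,j)$ *clash* if $x\sim y$ and $i,j$ are not adjacent in $H$.

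No two pairs of $K$ clash, and $A'\setminus K$ has at most $8qT$ pairs. Hence at most $16q^2\Delta T$ pairs of $A'$ take part in a clash.

As long as some remaining pair clashes with more than $\sqrt\Delta/q$ remaining pairs, consider the first such pair in a fixed order.

- If it belongs to $K$, record it and delete all pairs clashing with it.
- Otherwise, delete it.

No pair of $K$ is ever deleted. At termination, each vertex meets at most $\sqrt\Delta$ incompatible edges, so the result is an approximation of $K$.

Each recorded pair causes more than $\sqrt\Delta/q$ deletions. Thus at most $8q^2T/\sqrt\Delta$ pairs are recorded. The algorithm can be repeated knowing only $A'$ and the set of recorded pairs. Each $A'$ therefore gives at most
$$(2e\Delta^{3/2})^{8q^2T/\sqrt\Delta}$$
approximations. Multiplying by the bound in Lemma 5.2 and using $T\le2qn/\Delta$ proves Lemma 3.4. ∎

## 6. Comparing the dominant patterns

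It remains to prove Lemma 3.7. We adapt the truncation argument of Zahradník [21]. Polymers need not have connected boundaries, so their interaction is defined through their volumes.

### 6.1. The cluster expansion

Say that two polymers $S,S'$ *coexist* if they are disjoint, if $S\subset(S')^\circ$, or if $S'\subset S^\circ$. For a non-negative weight $u$ on polymers, let $Z_u(\Lambda)$ be the sum of $\prod u(S)$ over pairwise coexisting families in $\Lambda$. Grouping families by their maximal members gives
$$Z_u(\Lambda)=\sum_{\mathcal T}\prod_{S\in\mathcal T}u(S)Z_u(S^\circ),\tag{6.1}$$
where $\mathcal T$ ranges over disjoint families in $\Lambda$. By induction on $|\Lambda|$, it follows that $\Xi_Q=Z_{w_Q}$.

We use the Kotecký–Preiss theorem [16] in the following form. Consider a countable set of objects with weights $u$ and a symmetric, reflexive conflict relation $\nsim$. Suppose that a non-negative function $g$ satisfies
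$$\sum_{S'\nsim S}|u(S')|e^{g(S')}\le g(S)\qquad\text{for every }S .$$
Then the logarithm of the partition function of any finite set of objects is $\sum_{\mathcal X}\phi(\mathcal X)$, summed over its subsets $\mathcal X$ with connected conflict graph. The term $\phi(\mathcal X)$ depends only on the weights and conflicts within $\mathcal X$. Moreover, the sum of $|\phi(\mathcal X)|$ over all finite $\mathcal X$ with a member conflicting with $S$ is at most $g(S)$.

**Lemma 6.1.** *Let $\delta>0$. Suppose that $u\ge0$ is invariant under class-preserving automorphisms, and that $\sum_{S\ni v}u(S)e^{\delta|\partial S|}\le\delta$ for every $v$. Then there is a number $h(u)$ with $|h(u)|\le\delta$ such that, for every finite $\Lambda$,*
$$\big|\log Z_u(\Lambda)-h(u)|\Lambda|\big|\le2\delta|\partial\Lambda| .$$
*This number is unchanged when $u$ is composed with any automorphism of $G$.*

*Proof.* If $S'$ does not coexist with $S$, then $S'$ meets $\partial_\bullet S$, since it is connected. The hypothesis of the Kotecký–Preiss theorem thus holds with $g(S)=\delta|\partial_\bullet S|$.

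For each vertex $v$, add an auxiliary object of weight zero, with $g=\delta$, which conflicts with the polymers containing $v$. Writing $\overline{\mathcal X}$ for the union of the polymers in $\mathcal X$, we obtain
$$\sum_{\mathcal X:\,v\in\overline{\mathcal X}}|\phi(\mathcal X)|\le\delta .$$

Put
$$h_v=\sum_{\mathcal X:\,v\in\overline{\mathcal X}}\frac{\phi(\mathcal X)}{|\overline{\mathcal X}|}.$$
This depends only on the class of $v$. Let $h(u)$ be the average of its two values.

The difference between $\sum_{v\in\Lambda}h_v$ and $\log Z_u(\Lambda)$ comes from those $\mathcal X$ whose union meets both $\Lambda$ and its complement. This union is connected, so it meets $\partial_\bullet\Lambda$. The difference is therefore at most $\delta|\partial\Lambda|$ in absolute value.

By regularity, the numbers of even and odd vertices in $\Lambda$ differ by at most $|\partial\Lambda|/\Delta$. Replacing each $h_v$ by $h(u)$ thus adds an error of at most $\delta|\partial\Lambda|$. ∎

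### 6.2. Proof of Lemma 3.7

For each dominant pattern $Q$, put $w'_Q=\min\{w_Q,3u_Q\}$. By Proposition 3.6, Lemma 6.1 applies to $w'_Q$ with $\delta=\eta$. Define
$$h_Q=h(w'_Q),\qquad h=\max_Qh_Q,\qquad\mathcal P=\{Q:h_Q=h\}.$$
All definitions respect automorphisms of $H$. A class-exchanging automorphism of $G$ exchanges the two sides of each pattern. Hence $\mathcal P$ is non-empty and closed under equivalence.

We prove by induction on $|\Lambda|$ that, for all dominant $Q$,
$$\Xi_Q(\Lambda)\le\exp\big(h|\Lambda|+4\eta|\partial\Lambda|\big).\tag{6.2}$$
This is trivial for the empty set. Fix $\Lambda$ and $Q$, and write $a=h-h_Q\in[0,2\eta]$.

For a polymer $S\subset\Lambda$, the induction hypothesis applies to all subsets of $S^\circ$. It gives $\Xi^*(S)\le e^{h|S^\circ|}$, and hence
$$z_Q(S)\le\widehat w_Q(S)\,e^{h|S^\circ|}.\tag{6.3}$$
Call $S$ *small* if $a|S|\le1$, and *large* otherwise.

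**Small polymers.** We have $\Xi_Q\ge Z_{w'_Q}$ and $|\partial(S^\circ)|\le\Delta|\partial S|$. Thus (6.3) and Lemma 6.1 give, for every small $S\subset\Lambda$,
$$w_Q(S)\le\widehat w_Q(S)\,e^{a|S|+2\eta\Delta|\partial S|}\le3u_Q(S).\tag{6.4}$$
In other words, $w_Q=w'_Q$ on these polymers.

Every polymer inside a small polymer is small. By (6.1), for any $\Lambda'\subset\Lambda$, the part of $\Xi_Q(\Lambda')$ involving only small polymers is therefore at most
$$Z_{w'_Q}(\Lambda')\le e^{h_Q|\Lambda'|+2\eta|\partial\Lambda'|}.\tag{6.5}$$
If $a=0$, every polymer is small, and (6.2) follows.

**Large polymers.** Suppose that $a>0$. Let $\mathcal T$ range over disjoint families of large polymers in $\Lambda$, and put $\Lambda_{\mathcal T}=\Lambda\setminus\bigcup\mathcal T$. Then
$$|\partial\Lambda_{\mathcal T}|\le|\partial\Lambda|+\sum_{S\in\mathcal T}|\partial S| .$$
Using (6.3), (6.5) and $|h|\le\eta$, we get
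$$\Xi_Q(\Lambda)\le e^{h|\Lambda|+2\eta|\partial\Lambda|}\sum_{\mathcal T}e^{-a|\Lambda_{\mathcal T}|}\prod_{S\in\mathcal T}\widehat w_Q(S)e^{3\eta|\partial S|}.\tag{6.6}$$

Let $u^*$ equal $u_Q$ on large polymers and zero on small ones. Large polymers satisfy $1<a|S|$, so Proposition 3.6 gives
$$\sum_{S\ni v}u^*(S)e^{a|\partial S|/2}\le a\sum_{S\ni v}|S|\,u_Q(S)e^{\eta|\partial S|}\le\frac a2 .$$
Lemma 6.1 therefore applies to $u^*$ with $\delta=a/2\le\eta$. Write $h^*=h(u^*)$, so that $|h^*|\le a/2$. Applying the lemma to both sides of (6.1) yields
$$e^{h^*|\Lambda|+2\eta|\partial\Lambda|}\ge Z_{u^*}(\Lambda)\ge\sum_{\mathcal T}\prod_{S\in\mathcal T}u_Q(S)\,e^{h^*|S|-3\eta\Delta|\partial S|}.$$

Divide by $e^{h^*|\Lambda|}$. Since $h^*\le a$ and $\Delta^{-3}-3\eta\Delta\ge3\eta$, the sum in (6.6) is at most $e^{2\eta|\partial\Lambda|}$. This proves (6.2) and completes the induction.

For $Q\in\mathcal P$ we have $a=0$, so (6.4) holds for every polymer. This proves Lemma 3.7. ∎

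## References

1. I. Benjamini, H. Finucane and R. Tessera, *On the scaling limit of finite vertex transitive graphs with large diameter*, Combinatorica 37 (2017).
2. B. Bollobás, *The Art of Mathematics: Coffee Time in Memphis*, Cambridge University Press, 2006, Problem 45.
3. S. Cannon, T. Helmuth and W. Perkins, *Pirogov–Sinai theory for the hard-core model beyond lattices*, arXiv:2411.07809.
4. T. Coulhon and L. Saloff-Coste, *Isopérimétrie pour les groupes et les variétés*, Rev. Mat. Iberoamericana 9 (1993).
5. H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo and A. Yadin, *Existence of phase transition for percolation using the Gaussian free field*, Duke Math. J. 169 (2020).
6. P. Easo, F. Severo and V. Tassion, *Counting minimal cutsets and $p_c<1$*, Forum Math. Pi (2025).
7. J. Engbers and D. Galvin, *$H$-coloring tori*, J. Combin. Theory Ser. B 102 (2012).
8. O. N. Feldheim and Y. Spinka, *Long-range order in the 3-state antiferromagnetic Potts model in high dimensions*, J. Eur. Math. Soc. 21 (2019); arXiv:1511.07877.
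9. D. Galvin and J. Kahn, *On phase transition in the hard-core model on $\mathbb Z^d$*, Combin. Probab. Comput. 13 (2004).
10. D. Galvin, J. Kahn, D. Randall and G. Sorkin, *Phase coexistence and torpid mixing in the 3-coloring model on $\mathbb Z^d$*, SIAM J. Discrete Math. 29 (2015).
11. D. Hadas and R. Peled, *On the critical fugacity of the hard-core model on regular bipartite graphs*, arXiv:2603.27144.
12. I. Hartarsky, F. Severo and A. Teixeira, *Weighted isoperimetry implies percolation*, arXiv:2609.07768.
13. M. Jenssen and P. Keevash, *Homomorphisms from the torus*, Adv. Math. 430 (2023).
14. D. R. Karger, *Global min-cuts in RNC, and other ramifications of a simple min-cut algorithm*, Proc. SODA, 1993.
15. D. J. Kleitman and K. J. Winston, *On the number of graphs without 4-cycles*, Discrete Math. 41 (1982).
16. R. Kotecký and D. Preiss, *Cluster expansion for abstract polymer models*, Comm. Math. Phys. 103 (1986).
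17. R. Peled, *High-dimensional Lipschitz functions are typically flat*, Ann. Probab. 45 (2017).
18. R. Peled and Y. Spinka, *Rigidity of proper colorings of $\mathbb Z^d$*, Invent. Math. 232 (2023).
19. R. Peled and Y. Spinka, *Long-range order in discrete spin systems*, arXiv:2010.03177.
20. A. A. Sapozhenko, *On the number of connected subsets with given cardinality of the boundary in bipartite graphs*, Metody Diskret. Analiz. 45 (1987).
21. M. Zahradník, *An alternate version of Pirogov–Sinai theory*, Comm. Math. Phys. 93 (1984).
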